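\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sys}{{\rm sys}}
\newcommand{\area}{{\rm area}}
\newcommand{\length}{{\rm length}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\cf}{{\it cf.}}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp bounds for independent loops on surfaces and the geometry of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to universal constants, how long the shortest independent loops of a surface and the shortest independent periods of its Jacobian can be.

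First, let $1\le k\le g$ and $h=g-k+1$. We show that every closed orientable Riemannian surface of genus $g$ and area $A$ carries $k$ homologically independent loops of length at most $16\log(2h+1)\sqrt{A/h}$. Hyperbolic examples show that this order is optimal for all $g$ and $k$. This sharpens a theorem of Balacheff, Parlier and Sabourau.

Then, we prove a conjecture of Balacheff, Karam and Parlier on the minimal length product of a $\Z_2$-homology basis.

Finally, we find the optimal order of the $k$-th successive minimum of a Jacobian for every $k\le g$. For $k=g$, its square can be of order $g^{1/3}$ and no larger. It follows that the number of period vectors in the logarithmic bound of Balacheff, Parlier and Sabourau cannot be improved.
\end{abstract}

\maketitle

\section{Introduction}

A closed surface of large genus and given area has many short loops. We are interested in how many of them are independent in homology, and in how fast their lengths can grow as more of them are required. We also consider the conformal version of this question, where loops are replaced with the periods of the Jacobian.

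\medskip

Let $M$ be a closed orientable Riemannian surface of genus $g$. Its \emph{$k$-th homological systole} $\sys_k(M)$ is the least $L$ such that $M$ has $k$ loops of length at most $L$ which are independent in $H_1(M;\Z)$. Pinching $g$ disjoint independent curves shows that the area does not control $\sys_{g+1}$, so the natural range is $1\le k\le g$. Its two ends were settled by M.~Gromov \cite[2.C]{gro96}, \cite[1.2.D']{gro83}: for area $4\pi(g-1)$, we have $\sys_1\le C\log g$ and $\sys_g\le C\sqrt g$. Both orders are attained, by surfaces of P.~Buser and P.~Sarnak \cite{BS94} and by Buser's hairy torus with its tips glued in pairs \cite{bus92}.

In between, F.~Balacheff, H.~Parlier and S.~Sabourau \cite{BPS} proved that
\begin{equation}\label{eq:BPS}
\sys_{[\lambda g]}(M)\le \frac{2^{18}}{1-\lambda}\,\frac{\log(g+1)}{\sqrt g}\,\sqrt{\area(M)}
\end{equation}
for $\lambda\in(0,1)$, and that the coefficient must be unbounded as $\lambda\to1$. For translation surfaces, a bound with a much smaller constant and the same factor $1/(1-\lambda)$ was recently obtained in \cite{BDMM}. Our first result gives the exact order in the whole range.

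\begin{theorem}\label{theo:A}
Let $1\le k\le g$ and $h=g-k+1$. Every closed orientable Riemannian surface $M$ of genus $g$ satisfies
\begin{equation}\label{eq:A}
\sys_k(M)\le 16\,\frac{\log(2h+1)}{\sqrt h}\,\sqrt{\area(M)}.
\end{equation}
Conversely, there is a universal constant $c>0$ such that, for all $g\ge2$ and $1\le k\le g$, some hyperbolic surface of genus $g$ satisfies the reverse inequality with $c$ in place of $16$.
\end{theorem}

Thus the coefficient in \eqref{eq:BPS} can be replaced with $32/\sqrt{1-\lambda}$, and this dependence on $\lambda$ is optimal. Note that the right-hand side of \eqref{eq:A} depends on $g$ and $k$ only through $g-k$.

The upper bound is the diagonal case of an inequality involving two indices. Let $M$ be any closed Riemannian surface, orientable or not, with $\beta=\dim H_1(M;\Z_2)\ge1$. Define $\ell_1\le\dots\le\ell_\beta$ in the same way as the $\sys_k$, using independence in $H_1(M;\Z_2)$. In the orientable case, $\sys_k\le\ell_k$.

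\begin{theorem}\label{theo:B}
If $i\le j$ and $b=\beta+2-i-j\ge1$, then
$$
\ell_j\le 32\log(b+1)\,\max\left\{\sqrt{\frac{\area(M)}{2b}},\ \frac{\area(M)}{b\,\ell_i}\right\}.
$$
\end{theorem}

For $i=1$, we recover the bound of \cite[Theorem 1.1]{BPS} on independent loops of surfaces with systole bounded from below. A multiscale version of the same argument controls the product of all the $\ell_i$.

\begin{theorem}\label{theo:C}
Every closed Riemannian surface $M$ with $\beta\ge1$ has a $\Z_2$-homology basis $\gamma_1,\dots,\gamma_\beta$ with
$$
\prod_{i=1}^\beta\length(\gamma_i)\le\big(10^4\log(\beta+1)\big)^\beta\left(\frac{\area(M)}{\beta}\right)^{\beta/2}.
$$
\end{theorem}

This was conjectured by F.~Balacheff, S.~Karam and H.~Parlier \cite[Conjecture 1.6]{BKP}. They obtained the bound $2^\beta\area(M)^{\beta/2}$ in general, and the conjectured one for orientable surfaces with large enough systole. By \cite{BS94}, the result is optimal up to the value of the constant.

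\medskip

In the second part of this article, we turn to Jacobians. For a closed Riemann surface $X$ of genus $g$ and $\Omega\in H^1(X;\R)$, let $|\Omega|^2$ be the infimum of $\int_X\omega\wedge*\omega$ over the closed forms $\omega$ representing $\Omega$. Denote by $\Lambda_k(X)$ the least $T$ such that the lattice $H^1(X;\Z)$ has $k$ independent vectors with $|\Omega|^2\le T$. Here again, $\Lambda_{g+1}$ is unbounded in each genus.

Buser and Sarnak \cite{BS94} showed that $\sup_X\Lambda_1(X)$ has order $\log g$. The upper bound was extended to $\Lambda_2$ by B.~Muetzel \cite{mue}, and to $\Lambda_{[\lambda g]}$ in \cite[Corollary 1.5]{BPS}. Whether more vectors satisfy a logarithmic bound was left open in \cite{BPS}.

\begin{theorem}\label{theo:D}
Let $1\le k\le g$ and $h=g-k+1$, and set
$$
F(g,k)=\left(\frac gh\cdot\frac{\log^2(h+1)\,\log(g+1)}{\log(g/h+1)}\right)^{1/3}.
$$
There are universal constants $c,C>0$ such that
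$$
c\,F(g,k)\le\sup_X\Lambda_k(X)\le C\,F(g,k),
$$
where the supremum is over all closed Riemann surfaces of genus $g$.
\end{theorem}

\begin{corollary}\label{coro:E}
The supremum of $\Lambda_g$ in genus $g$ has order $g^{1/3}$. If $k(g)/g\to1$, with $k(g)\le g$, then $\sup_X\Lambda_{k(g)}(X)/\log g\to\infty$.
\end{corollary}

In Theorems \ref{theo:A}, \ref{theo:C} and \ref{theo:D}, we determine orders of growth only, and not the best constants.

\medskip

To prove Theorems \ref{theo:A}--\ref{theo:C}, we follow \cite{BPS} in applying a girth inequality to the nerve of a covering by balls. We do not cut the surface or regularize its metric. Instead, we cover only the points around which balls have large area, and use L.~Guth's minimizing cycle argument \cite{guth} to see that these points carry enough homology. The collar estimate of \cite{BS94}, combined with \eqref{eq:A}, would only give $\Lambda_g\le C\sqrt g$. To reach the exponent $1/3$, we replace most thin handles with a measure recording their conductance, and apply \eqref{eq:A} in a metric adapted to this measure. The matching examples are obtained by connecting a surface of large systole to an expander graph.

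Throughout, $c$ and $C$ denote positive universal constants which may change from line to line. Logarithms are natural, balls are open and loops are piecewise smooth. Homology has $\Z_2$ coefficients unless otherwise indicated. We say that a loop lies in, or outside, a subspace of $H_1$ if its class does.

\section{Independent loops on Riemannian surfaces}\label{sec:loops}

Here we prove Theorem \ref{theo:B} and the upper bound in Theorem \ref{theo:A}. Surfaces need not be connected in the first three statements.

We use the Bollob\'as--Szemer\'edi--Thomason inequality \cite{BT97,BSz} in the form given in \cite{BPS}: a finite metric graph $\Gamma$ with first Betti number $b\ge1$ contains an embedded cycle of length at most
\begin{equation}\label{eq:BST}
4\,\frac{\log(b+1)}{b}\,\length(\Gamma).
\end{equation}
The next lemma adapts the nerve construction of \cite[Section 2]{BPS}.

\begin{lemma}\label{lem:nerve}
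Let $Y$ be a compact Riemannian surface, possibly with boundary, and $V$ a subspace of $H_1(Y)$. Let $S\subset Y$ be covered by $n$ balls $B(x_p,R_p)$ with $R_p\le R$. Suppose that the loops of $S$ span a subspace of $H_1(Y)/V$ of dimension at least $b\ge1$. Then:
\begin{enumerate}
\item some loop outside $V$ has length at most $8\log(b+1)\big(R+\frac1b\sum_pR_p\big)$;
\item if $b>\Delta n$ for an integer $\Delta\ge2$, some loop outside $V$ has length at most $4R\big(1+\frac{\log n}{\log\Delta}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We can assume that all loops of length less than $4R$ lie in $V$, since both bounds are at least $4R$. Consider the graph with vertices $p$ and an edge $pq$ of length $R_p+R_q$ whenever the two corresponding balls meet. Map this edge to a shortest path from $x_p$ to $x_q$.

Divide a loop of $S$ into very short arcs, each contained in one of the balls, and join the endpoints of each arc to the center of its ball. This shows that the loop differs from the image of a cycle of the graph by a sum of loops of length less than $4R$. Hence the homology of the graph has an image of dimension at least $b$ in $H_1(Y)/V$.

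Keep a spanning forest and $b$ further edges whose fundamental cycles are independent modulo $V$. Then repeatedly delete the vertices of degree at most one. The resulting graph $\Gamma$ has first Betti number $b$, and each of its embedded cycles maps to a loop outside $V$. Its degrees are at least two and $\sum_p(\deg p-2)\le2b$. Therefore
$$
\length(\Gamma)=\sum_p\deg(p)R_p\le2\sum_pR_p+2bR,
$$
and (1) follows from \eqref{eq:BST}.

If $b>\Delta n$, repeatedly deleting the vertices of degree at most $\Delta$ leaves a nonempty subgraph of minimal degree at least $\Delta+1$. If this subgraph has no cycle with at most $2t$ edges, then $\Delta^t\le n$. Taking $t=[\log n/\log\Delta]+1$ gives (2).
\end{proof}

For a closed surface $M$ and $s>0$, set
$$
M_s=\{x\in M\mid\area\,B(x,s)\ge2s^2\}.
$$
The area estimate in the following proof is Guth's stability lemma \cite{guth}, with the constant of K.~Nakamura \cite{nak}; see also \cite{BKP}.

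\begin{lemma}\label{lem:thick}
Let $M$ be a closed Riemannian surface with $\dim H_1(M)=\beta$, and let $V\subset V'$ be subspaces of $H_1(M)$. If all loops of length less than $2s$ lie in $V$, then the loops of $M_s$ span a subspace of $H_1(M)/V'$ of dimension at least $\beta-\dim V-\dim V'$.
\end{lemma}

\begin{proof}
The orthogonal $V^\perp$ for the intersection form has dimension $\beta-\dim V$. It suffices to show that each of its classes is, modulo $V$, a sum of loops of $M_s$.

Represent such a class by a finite family $z$ of loops of least total length. It exists by the Ascoli theorem. It consists of disjoint simple closed geodesics, since a doubled geodesic could be dropped and a crossing could be resolved and shortened. The components of length less than $2s$ lie in $V$. Let $x$ be a point on any other component. We show that $x\in M_s$.

Choose a smooth function $f$ with $|f-d(x,\cdot)|<\varepsilon$ and $|df|\le1+\varepsilon$ on the component of $x$ in $M$. For almost every $t\in(\varepsilon,s-\varepsilon)$, the set $B=\{f\le t\}$ is a subsurface of $B(x,s)$ with boundary transverse to $z$. Every loop of $B(x,s)$ is a sum of loops of length less than $2s$, so it meets $z$ an even number of times. Thus $z$ divides $B$ into two regions $B_0$ and $B_1$, with one on each side of every arc of $z\cap B$. Comparing $z$ with $z+\partial B_0$ and $z+\partial B_1$, and adding the two inequalities, we obtain
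$$
\length(\partial B)\ge2\,\length(z\cap B)\ge4(t-\varepsilon).
$$
The coarea formula gives $\area\,B(x,s)\ge2s^2$ as $\varepsilon\to0$.
\end{proof}

\begin{proposition}\label{prop:main}
Let $M$ be a closed Riemannian surface of area $A$ with $\dim H_1(M)=\beta$. Let $V\subset V'$ be subspaces of $H_1(M)$, and let $b$ be an integer with $1\le b\le\beta-\dim V-\dim V'$. The least lengths $L$ and $L'$ of loops outside $V$ and $V'$ satisfy
$$
L'\le32\log(b+1)\max\left\{\sqrt{\frac A{2b}},\frac A{bL}\right\}.
$$
In particular, if $\dim V\le\beta/2-h$ for an integer $h\ge1$, then
\begin{equation}\label{eq:rel}
L\le16\log(2h+1)\sqrt{A/h}.
\end{equation}
\end{proposition}

\begin{proof}
Set $s=\min\{L/2,\sqrt{A/(2b)}\}$. A maximal $2s$-separated subset of $M_s$ has at most $A/(2s^2)$ points, and the balls of radius $2s$ around them cover $M_s$. By Lemmas \ref{lem:thick} and \ref{lem:nerve},
$$
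L'\le16\log(b+1)\left(s+\frac A{2bs}\right)\le16\log(b+1)\,\frac A{bs}.
$$
This is the first inequality. For the second, take $V'=V$ and $b=2h$. Either $L\le\sqrt{A/h}$, or the maximum equals $\frac12\sqrt{A/h}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:B} and of inequality \eqref{eq:A}]
Choose loops $\gamma_1,\dots,\gamma_\beta$ successively, with $\gamma_i$ a shortest loop outside
\begin{equation}\label{eq:flag}
V_i=\langle\gamma_1,\dots,\gamma_{i-1}\rangle.
\end{equation}
They form a basis and $\length(\gamma_i)=\ell_i$. Apply Proposition \ref{prop:main} to $V_i\subset V_j$, and inequality \eqref{eq:rel} to $V_k$, which has dimension $g-h$.
\end{proof}

\begin{remark}
Summing \eqref{eq:A} over $k$, we find $g$ independent loops of total length at most $32\sqrt g\,\log(2g+1)\sqrt{\area(M)}$. This is the optimal order. The bound in \cite[Section 4]{BPS} has $g^{3/4}\sqrt{\log g}$ in place of $\sqrt g\log g$.
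\end{remark}

\section{Length products over homology bases}

In this section, we pair each short loop $\gamma_i$ with the long loop $\gamma_{\beta+1-i}$. The point is that pairs whose short loops have very different lengths use essentially disjoint parts of the area. We detect this with balls of variable radius.

\begin{proof}[Proof of Theorem \ref{theo:C}]
Let $A=\area(M)$ and $r_0=\sqrt{A/\beta}$. We use the basis \eqref{eq:flag}.

\medskip
\noindent{\it Step 1.}
For $x\in M$, let $r(x)$ be the largest $r\le r_0$ with $x\in M_r$. This function has a positive lower bound, since small balls are almost Euclidean and $\pi>2$. By the Vitali covering argument, there are finitely many disjoint balls $B(x_p,\varrho_p)$, with $\varrho_p=r(x_p)$, such that every $x$ lies in some $B(x_p,3\varrho_p)$ with $\varrho_p\ge r(x)/2$. Note that $\sum_p\varrho_p^2\le A/2$.

For integers $t\ge0$, set
$$
s_t=2^{-t}r_0,\qquad\Sigma_t=\sum_{\varrho_p\ge s_t/2}\varrho_p,\qquad y_t=\frac{s_t\Sigma_t}{r_0^2}.
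$$
The balls $B(x_p,3\varrho_p)$ with $\varrho_p\ge s_t/2$ cover $M_{s_t}$. Moreover,
\begin{equation}\label{eq:y}
\sum_ty_t=\frac1{r_0^2}\sum_p\varrho_p\sum_{s_t\le2\varrho_p}s_t\le\frac4{r_0^2}\sum_p\varrho_p^2\le2\beta.
\end{equation}

\medskip
\noindent{\it Step 2.}
Divide the indices $i\le(\beta+1)/2$ into intervals $I_t$. The interval $I_0$ is defined by $\ell_i\ge2r_0$ and, for $t\ge1$, the interval $I_t$ is defined by $2s_t\le\ell_i<4s_t$.

Let $i$ be the $n$-th element of $I_t$, let $a=i-n+1$ be its first element, and let $j=\beta+1-i\ge i$. All loops of length less than $2s_t$ lie in $V_a$, and $\beta-\dim V_a-\dim V_j=n$. Lemmas \ref{lem:thick} and \ref{lem:nerve} give
$$
\ell_j\le K\left(r_0+\frac{\Sigma_t}n\right),\qquad K=24\log(\beta+1).
$$
Use $\ell_i\le\ell_j$ if $t=0$, and $\ell_i<4s_t$ if $t\ge1$. In both cases,
$$
\ell_i\ell_j\le(Kr_0)^2\left(1+\frac{y_t}n\right)^2.
$$

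\medskip
\noindent{\it Step 3.}
We multiply these inequalities, taking the square root of the one with $i=j$ if $\beta$ is odd. Since $\prod_{n=1}^N(1+y/n)\le(N+y)^N/N!\le e^{N+y}$, inequality \eqref{eq:y} yields
$$
\prod_{i=1}^\beta\ell_i\le(Kr_0)^\beta\exp\Big(2\sum_t(|I_t|+y_t)\Big)\le(e^6Kr_0)^\beta.
$$
The result follows since $24e^6<10^4$.
\end{proof}

\section{Hyperbolic surfaces with few short loops}

This section completes the proof of Theorem \ref{theo:A}. As in the hairy torus and in \cite[Section 5]{BPS}, we attach many thin handles to a surface with large systole. Bloch's theorem replaces the explicit polygons used there.

Recall that in every genus $g\ge2$ there is a closed hyperbolic surface with no noncontractible loop shorter than $c\log g$, \cf~\cite{BS94}. See \cite{KS25,cai} for explicit constants.

\begin{lemma}\label{lem:bloch}
Let $B$ be a closed hyperbolic surface and $P$ a finite subset meeting every ball of radius $r$. The complete hyperbolic length element of $B\setminus P$ is at least $c/r$ times that of $B$.
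\end{lemma}

\begin{proof}
Let $\mathbb D\to B\setminus P$ be a universal covering taking $0$ to a given point $x$. Lift it to a holomorphic map $f$ from $\mathbb D$ to the universal cover $\mathbb D$ of $B$, with $f(0)=0$. The ratio of the two length elements at $x$ is $1/|f'(0)|$. By Bloch's theorem, $f(\mathbb D)$ contains a Euclidean disk of radius $c|f'(0)|$, hence a hyperbolic ball of that radius. This ball misses the lifts of $P$, so $c|f'(0)|\le r$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{theo:A}]
Set $D=g/h$. We need a hyperbolic surface with $\sys_k\ge c\sqrt D\log(h+1)$. If $D$ is at most a fixed constant $D_0$, a surface of systole at least $c\log g$ will do. Suppose that $D\ge D_0$, with $D_0$ large.

Let $B$ have genus $h+1$ and systole at least $c\log(h+1)$. Set $r=4/\sqrt D$ and $n=g-h-1\ge g/2$. Balls of radius $r/2$ in $B$ are embedded, so a maximal $r$-separated set has at most $16h/r^2=g$ points. Complete it to a set $P$ of $2n$ points. By Lemma \ref{lem:bloch}, every loop of $B\setminus P$ which is nontrivial in $H_1(B;\Z)$ has length at least $c\sqrt D\log(h+1)$ in the complete hyperbolic metric.

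Open the cusps into boundary geodesics of length $\varepsilon$, keeping the other Fenchel--Nielsen coordinates, and glue these geodesics in pairs. We obtain a closed hyperbolic surface $M$ of genus $g$ with $n=k-2$ distinguished geodesics. As $\varepsilon\to0$, the widths of their collars tend to infinity. The complement of the collars converges in the bi-Lipschitz sense to the complement of the standard cusp neighborhoods in $B\setminus P$, \cf~\cite[Chapters 3 and 4]{bus92}.

A shortest loop outside the rational span of the distinguished geodesics is a simple closed geodesic of length at most $\sys_k(M)$. By the collar theorem, it either traverses one of their collars or avoids them all. In the second case, it is nontrivial in $H_1(B;\Z)$. For small $\varepsilon$, both cases give the desired bound.
\end{proof}

\section{Short vectors in the Jacobian of a Riemann surface}\label{sec:jac}

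Here we prove the upper bound in Theorem \ref{theo:D}. In this section and the next, we write $S^1=\R/\Z$, $F=F(g,k)$ and
$$
D=\frac gh,\qquad\kappa=\frac{\log(g+1)}{\log(D+1)}\ge1,\qquad m=\frac F\kappa.
$$
Then
\begin{equation}\label{eq:F}
F=m\kappa=\log(h+1)\sqrt{D/m},\qquad c\sqrt D\le m^{3/2}\le\sqrt D\,\log(D+1).
\end{equation}
Indeed, $m^{3/2}=\sqrt D\,\log(h+1)\log(D+1)/\log(g+1)$, and $h+1\le g+1\le(h+1)(D+1)$.

\subsection{Weighted surfaces}

\begin{definition}
A \emph{weighted surface} is a closed Riemann surface $Z$, possibly disconnected and with no sphere component, together with a finite absolutely continuous measure $\mu$. Its \emph{size} is $A=g(Z)+\mu(Z)$, where $g(Z)$ is the total genus. The \emph{cost} of a Lipschitz map $u:Z\to S^1$ is
$$
\E(u)=\int_Z|du|^2+\mu(\{u\ne0\}).
$$
Let $[u]\in H_1(Z)$ be the Poincar\'e dual of the class of $du$ modulo $2$. Denote by $V(Z,T)$ the span of the classes $[u]$ with $\E(u)\le T$, and set
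$$
\delta(Z,T)=g(Z)-\dim V(Z,T).
$$
\end{definition}

If $X$ carries the zero measure and $\Lambda_k(X)>T$, then $\dim V(X,T)\le k-1$, that is, $\delta(X,T)\ge h$.

The following lemma provides a metric in which lengths control costs. Its third step is a weighted version of the collar estimate of \cite{BS94}.

\begin{lemma}\label{lem:model}
A weighted surface $(Z,\mu)$ of size $A$ carries a smooth conformal metric $\tau$ and at most $CA$ disjoint closed annuli $N_e$, called \emph{necks}, with the following properties. Let $Q$ be the closure of the complement of the necks.
\begin{enumerate}
\item Each $N_e$ is conformal to a flat cylinder $S^1\times[0,m_e]$ with $m_e\ge4$, on which $\tau$ is $C$-bi-Lipschitz to the flat metric. Moreover, $\mu(N_e)\le1$.
\item We have $\area_\tau(Q)\le CA$, and every unit ball for the intrinsic metric of $Q$ has area at least $c$.
\item For every $T$, all loops of $\tau$-length at most $cT$ lie in $V(Z,T)$.
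\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1.}
On a component of genus at least two, start with the hyperbolic metric. In the collar of each closed geodesic of length less than $1$, consider the equidistant circles of length at most $1$, and divide the length element along each of them by its length. These circles then fill a flat cylinder of circumference $1$. On a torus, take the flat metric of systole $1$ and view the complement of a shortest closed geodesic as a flat cylinder.

We obtain a continuous conformal length element $\rho$ with at most $3g(Z)$ flat cylinders, outside which the area is at most $4\pi g(Z)$. By the collar theorem \cite[Chapter 4]{bus92}, there is a universal $\varepsilon_0\in(0,1/2)$ such that all $\rho$-balls of radius $\varepsilon_0$ are $C$-bi-Lipschitz to Euclidean disks. In particular, loops shorter than $\varepsilon_0$ are contractible and areas of balls grow at most exponentially. Fix a universal $a$ such that $\int e^{-a\,d_\rho(x,y)}dA_\rho(x)\le C$ for every $y$, and set
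$$
\psi(x)=\int_Ze^{-a\,d_\rho(x,y)}\,d\mu(y),\qquad\omega=\sqrt{4+\psi}.
$$
Then
\begin{equation}\label{eq:omega}
|d\psi|_\rho\le a\psi,\quad|d\omega|_\rho\le a\omega,\quad\int_Z\psi\,dA_\rho\le C\mu(Z),\quad\mu(B_\rho(x,1))\le C\omega(x)^2.
\end{equation}
Choose $\tau$ smooth with $\omega\rho\le\tau\le2\omega\rho$.

\medskip
\noindent{\it Step 2.}
Divide each flat cylinder of height at least $1$ into segments of height between $1$ and $2$. Mark the first and last segments, those on which $\psi$ exceeds $1$ somewhere, and those on which the integer part of $t\mapsto\mu(S^1\times[0,t])$ changes. By \eqref{eq:omega}, at most $CA$ segments are marked.

The necks are the maximal runs of at least four unmarked segments. They satisfy (1). Also $\area_\rho(Q)\le CA$, so $\area_\tau(Q)\le4\int_Q(4+\psi)\,dA_\rho\le CA$. Each end of a neck is adjacent to a marked segment. Hence the unit ball of $(Q,\tau)$ at $x$ contains a region of $\rho$-area at least $c/\omega(x)^2$ on which $\omega\ge c\,\omega(x)$. This proves (2).

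\medskip
\noindent{\it Step 3.}
Let $\gamma$ be a $\tau$-shortest loop outside $V(Z,T)$, if there is one, and let $L$ be its length. It suffices to find $u$ with $[u]=[\gamma]$ and $\E(u)\le CL$, for then $CL>T$.

No path joining two points of $\gamma$ is shorter than both arcs of $\gamma$ between them, since otherwise $\gamma$ would be a sum of two shorter loops. In particular, $\gamma$ is a simple closed geodesic. Cut $Z$ along $\gamma$. We claim that the two sides are at $\rho$-distance at least some universal $\varepsilon_1\in(0,\varepsilon_0)$. Indeed, a path of $\rho$-length less than $\varepsilon_1$ from a point $x$ on one side to the other side has $\tau$-length at most $C\varepsilon_1\omega(x)$. So does an arc of $\gamma$ with the same endpoints. By \eqref{eq:omega}, this arc has $\rho$-length at most $C\varepsilon_1$ if $\varepsilon_1$ is small. The path and the arc then form a contractible loop having odd intersection with $\gamma$, which is absurd.

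Let $\varepsilon_1t$ be the $\rho$-distance to one side in the cut surface. For $s\in[0,1/2]$, define
$$
u_s=\min\{1,\max\{0,\omega\cdot(t-s)\}\}\pmod 1.
$$
Since $\omega\ge2$, this is a Lipschitz map on $Z$ with $[u_s]=[\gamma]$. It is nonzero exactly where $0<t-s<1/\omega$, and there $|du_s|_\rho\le C\omega$. If $s$ is uniformly distributed, a point $x$ belongs to this set with probability at most $2/\omega(x)$. Thus the mean of $\E(u_s)$ is at most
$$
C\int_W\omega\,dA_\rho+2\int_W\frac{d\mu}\omega,
$$
where $W$ is the $\varepsilon_1$-neighborhood of $\gamma$ for $\rho$. Divide $\gamma$ into arcs of $\rho$-length between $\varepsilon_0/2$ and $\varepsilon_0$, starting at points $x_i$. The balls $B_\rho(x_i,1)$ cover $W$. By \eqref{eq:omega}, the last expression is at most $C\sum_i\omega(x_i)\le CL$.
\end{proof}

We call the components of $Q$ \emph{pieces}. Let $G$ be the graph with a vertex for each piece and an edge of length $m_e$ for each neck. A subgraph of $G$ determines a subsurface $Y\subset Z$. We denote by $\widehat Y$ the closed surface obtained by attaching disks to $\partial Y$.

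\begin{lemma}\label{lem:count}
Suppose that $V\subset H_1(Z)$ contains the cores of the necks and the homology of every piece not in $Y$. Let $U\subset H_1(Y)$ be the preimage of $V$, and $\widehat U$ the image of $U$ in $H_1(\widehat Y)$. Then
$$
g(\widehat Y)-\dim\widehat U\ge g(Z)-\dim V.
$$
\end{lemma}

\begin{proof}
Collapse each neck to a segment. The resulting space $\overline Z$ has first homology $H_1(G)\oplus\bigoplus_PH_1(\widehat P)$, where $P$ runs over the pieces. We have $g(Z)=b_1(G)+\sum_Pg(P)$. The map $H_1(Z)\to H_1(\overline Z)$ is onto and its kernel, of dimension $b_1(G)$, is spanned by the cores. If $\overline V$ is the image of $V$, then
$$
g(Z)-\dim V=\sum_Pg(P)-\dim\overline V.
$$
The surface $\widehat Y$ collapses in the same way onto a subspace of $\overline Z$ whose homology injects into $H_1(\overline Z)$. If $\overline U$ is the image of $\widehat U$, the same count gives
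$$
g(\widehat Y)-\dim\widehat U\ge\sum_{P\subset Y}g(P)-\dim\overline U.
$$
Finally, $\overline V$ contains the direct sum $\overline U\oplus\bigoplus_{P\not\subset Y}H_1(\widehat P)$.
\end{proof}

\begin{proposition}\label{prop:end}
If a weighted surface of size $A$ satisfies $\delta(Z,T)\ge h\ge1$, then
$$
T\le C\log(h+1)\sqrt{A/h}.
$$
\end{proposition}

\begin{proof}
Since $A\ge h$, we can assume that $T$ exceeds a large constant. Then $V=V(Z,T)$ contains the cores of the necks, and Lemma \ref{lem:count} with $Y=Q$ gives $\dim\widehat U\le g(\widehat Q)-h$. Take the attached disks to be round hemispheres. As $\partial Q$ has at most $CA$ components, each of length at most $C$, the area of $\widehat Q$ is at most $CA$.

By \eqref{eq:rel}, applied to a smooth approximation of this metric, some loop outside $\widehat U$ has length at most $C\log(h+1)\sqrt{A/h}$. We can push it off the hemispheres without lengthening it. It becomes a loop of $Q$ outside $V$, so its length exceeds $cT$.
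\end{proof}

\subsection{Trading handles for mass}

The next proposition reduces the size while preserving the lack of cheap classes. The cut is made at a random distance, as is customary in graph partitioning.

\begin{proposition}\label{prop:reduce}
There is a universal constant $C_1$ with the following property. Let $(Z,\mu)$ be a weighted surface of size $A$ and let $q\ge4$. Suppose that $\delta(Z,T)\ge1$ and
\begin{equation}\label{eq:T}
T\ge C_1\,q\left(1+\frac{\log A}{\log q}\right).
\end{equation}
Then there is a weighted surface $(Z',\mu')$ with
$$
g(Z')\le\frac{C_1A}{\sqrt q},\qquad\mu'(Z')\le3\mu(Z)+\frac{C_1A}q,\qquad\delta(Z',T/C_1)\ge\delta(Z,T).
$$
\end{proposition}

\begin{proof}
We use the metric and the necks of Lemma \ref{lem:model}, and write $V=V(Z,T)$.

\medskip
\noindent{\it Step 1: the new surface.}
Call a piece \emph{large} if its area is at least $q$. Any other piece has intrinsic diameter at most $Cq$, so its homology is generated by loops of length at most $Cq$. By \eqref{eq:T}, this homology lies in $V$, and so do the cores of the necks.

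Let $d$ be the distance in $G$ to the set of large pieces. For $R\in[0,q]$, let $Y$ be the union of the pieces and necks whose vertices and edges lie entirely in $\{d\le R\}$. Call a neck \emph{cut} if it meets $Y$ but is not contained in it. The neck $N_e$ is cut only for $R$ in an interval of length at most $m_e$. By averaging, we can fix $R$ such that
\begin{equation}\label{eq:cut}
\sum_{N_e\text{ cut}}\frac1{m_e}\le\frac{CA}q.
\end{equation}
Lemma \ref{lem:count} applies to $Y$, and gives $\dim\widehat U\le g(\widehat Y)-\delta(Z,T)$. In particular, $g(\widehat Y)\ge1$.

Each boundary circle $\alpha$ of $Y$ is an end of a cut neck $N_e$. Attach to it the conformal disk $(S^1\times[0,\infty))\cup\{\infty\}$, and identify $S^1\times[0,m_e/2]$ with the adjacent half of $N_e$. This makes $\widehat Y$ a Riemann surface. Let $I_\alpha=S^1\times[0,1]$, with flat probability measure $\nu_\alpha$, and set
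$$
w_\alpha=\frac1{m_e}+\mu(N_e)\le2,\qquad\mu'=\mu|_{Y\cup\bigcup I_\alpha}+\sum_\alpha w_\alpha\nu_\alpha.
$$
We obtain $(Z',\mu')$ from $(\widehat Y,\mu')$ by discarding the spheres. The bound on $\mu'(Z')$ follows from \eqref{eq:cut}.

\medskip
\noindent{\it Step 2: costs.}
Let $u:Z'\to S^1$ be Lipschitz, extended by zero to the spheres. We construct a map $\tilde u$ on $Z$ of comparable cost. Let $\theta:S^1\to S^1$ be the $2$-Lipschitz map of degree one which collapses $[-1/4,1/4]$ to $0$, and let $v=\theta\circ u$. Set $\tilde u=v$ on $Y$, and $\tilde u=0$ outside $Y$ and the half-necks adjacent to it. On the half-neck at $\alpha$, there are two cases. Write $E_\alpha=\int_{I_\alpha}|du|^2$.

Suppose that $v$ vanishes on a circle $S^1\times\{t\}$ of $I_\alpha$. Set $\tilde u=v$ up to this circle and $\tilde u=0$ beyond it. The cost on the half-neck is at most $4E_\alpha+\mu(I_\alpha\cap\{u\ne0\})$.

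Otherwise, lift $v$ to a real function on the attached disk, whose mean $\bar v$ on $I_\alpha$ lies in $[-1/2,1/2]$. Set $\tilde u=(1-t)v+t\bar v$ on $I_\alpha$, and let $\tilde u$ go linearly from $\bar v$ to $0$ as $t$ runs over $[1,m_e/2]$. By the Poincar\'e inequality, the cost on the half-neck is at most $CE_\alpha+w_\alpha$. In this case, $u$ takes a value outside $[-1/4,1/4]$ on every circle of $I_\alpha$. On each circle where $u$ also has a zero, the integral of $|du|^2$ is at least $1/4$. Hence $\nu_\alpha(\{u=0\})\le4E_\alpha$, and
$$
w_\alpha\le w_\alpha\nu_\alpha(\{u\ne0\})+8E_\alpha.
$$

Summing these estimates gives $\E(\tilde u)\le C\E(u)$, the costs being taken in $Z$ and $Z'$ respectively.

The map $\tilde u$ vanishes at the outer ends of the half-necks. By Lefschetz duality, it defines a class $y\in H_1(Y)$ whose image in $H_1(Z)$ is $[\tilde u]$. The image of $y$ in $H_1(\widehat Y)$ is $[u]$, because $\tilde u$ and $u$ are homotopic on $Y$ and $H^1(\widehat Y)\to H^1(Y)$ is injective. If $\E(u)\le T/C_1$, then $y\in U$. Therefore $V(Z',T/C_1)\subset\widehat U$, which proves that $\delta(Z',T/C_1)\ge\delta(Z,T)$.

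\medskip
\noindent{\it Step 3: the genus.}
We use the intrinsic metric of $(Y,\tau)$. The necks in $Y$ satisfy $m_e\le2q$. Thus every $x\in Y$ belongs to a connected union $S\subset Y$ of pieces and necks which contains a large piece and whose necks have $\sum m_e\le3q$. The values of the distance to $x$ on these necks form a set of measure at most $Cq$.

So, for a large universal constant $C_2$, one of the following holds. Either $S\subset B(x,C_2q-1)$, or $S\cap Q$ contains at least $q$ points whose distances to $x$ are less than $C_2q-1$ and differ pairwise by at least $2$. In both cases, Lemma \ref{lem:model}(2) shows that $Q\cap B(x,C_2q)$ has area at least $cq$. Taking a maximal $2C_2q$-separated set, we cover $Y$ by $n\le CA/q$ balls of radius $2C_2q$.

Now $H_1(Y)/U$ surjects onto $H_1(\widehat Y)/\widehat U$, whose dimension exceeds $g(Z')$. Set $\Delta=\lceil\sqrt q\,\rceil$. If $g(Z')>\Delta n$, Lemma \ref{lem:nerve}(2) provides a loop outside $U$ of length at most $Cq(1+\log A/\log q)$. For $C_1$ large, this contradicts \eqref{eq:T} and Lemma \ref{lem:model}(3). Hence $g(Z')\le\Delta n\le CA/\sqrt q$.
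\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{theo:D}]
By \eqref{eq:F}, we can take $q$ to be a universal multiple of $m$ with $q\ge4D^{1/3}$. Then $\log q\ge c\log(D+1)$. For sizes $A\le Cg$, the right-hand side of \eqref{eq:T} is therefore at most $Cm\kappa=CF$.

Suppose that $\Lambda_k(X)>T=C_0F$, with $C_0$ large, so that $\delta(X,T)\ge h$. Apply Proposition \ref{prop:reduce} to $X$ with the zero measure. We obtain a weighted surface of size at most $Cg/\sqrt q$ and mass at most $Cg/q$. A second application gives a weighted surface $Z''$ of size at most $Cg/q$ with $\delta(Z'',T/C_1^2)\ge h$. By Proposition \ref{prop:end} and \eqref{eq:F},
$$
T\le C\log(h+1)\sqrt{D/m}=CF.
$$
This is a contradiction for $C_0$ large enough.
\end{proof}

\section{Jacobians with few short vectors}

In this section, we prove the lower bound in Theorem \ref{theo:D}. If $D\le D_0$ for a fixed constant $D_0$, then $F\le C\log(g+1)$. In this range it suffices to use the theorem of \cite{BS94} that every genus $g\ge2$ contains a surface with $\Lambda_1\ge c\log g$, the case $g=1$ being trivial.

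We therefore assume that $D\ge D_0$. We first fix a small universal constant $\eta>0$, and then take $D_0$ large enough. Set $m'=m/\log D$. By \eqref{eq:F}, we have $1\le m'\le m$.

\medskip
\noindent{\it The base.}
Take a hyperbolic surface of genus $h+1$ and systole at least $c\log(h+1)$, and multiply its lengths by $\eta\sqrt D$. The resulting surface $B$ has area $4\pi\eta^2g$, curvature in $[-1,0]$ and injectivity radius at least $10$. A maximal $4$-separated set $P\subset B$ has $n$ points, where $n$ is comparable to $\eta^2g$ with constants independent of $\eta$.

\medskip
\noindent{\it The expander.}
The graphs of A.~Lubotzky, R.~Phillips and P.~Sarnak \cite{LPS} form a family of connected $6$-regular graphs with a uniform spectral gap and girth at least $c$ times the logarithm of the number of vertices. For every large prime $p\equiv1\pmod4$, one of them has $p(p^2-1)$ or $p(p^2-1)/2$ vertices. Choose such a graph $\Gamma$ with $n'$ vertices, where $2n\le n'\le Cn$. The spectral gap means that every complex function $f$ on its vertices, with mean $a$, satisfies
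\begin{equation}\label{eq:gap}
\sum_v|f(v)-a|^2\le C\sum_{\text{edges }vv'}|f(v)-f(v')|^2.
\end{equation}

We join the points of $P$ to distinct vertices of $\Gamma$ by \emph{connecting edges}, and obtain a complex $K$. In $K$, lengths in $B$ are divided by $\sqrt m$, the edges of $\Gamma$ have length $m'$, and the connecting edges have length $m$.

\begin{lemma}\label{lem:K}
The connecting edges can be chosen so that every loop which is nontrivial in $H_1(K;\Z)$ has length at least $cF$.
\end{lemma}

\begin{proof}
We add the edges one at a time, in the spirit of P.~Erd\H os and H.~Sachs \cite{ES}. Call the points of $P$ and the vertices of $\Gamma$ \emph{nodes}.

A path of length at most $3m$ inside $\Gamma$ has at most $3\log D$ edges. One inside $B$ has hyperbolic length at most $3m^{3/2}/(\eta\sqrt D)\le3\eta^{-1}\log(D+1)$. In both cases, at most $D^C$ nodes can be reached from a given node. At any stage, a path of length at most $3m$ uses at most three connecting edges, so the same bound holds for all such paths, with a larger $C$. Every point is within distance $m$ of a node. Hence at most $D^{C(1+t/m)}$ nodes lie within distance $t$ of a given node.

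Set $L=c_1m\kappa$, with $c_1$ small. If $L>m$, at most $D^{2Cc_1\kappa}\le\sqrt{g+1}<n$ nodes lie within distance $L$ of a given point of $P$. Fewer than $n$ vertices are already used, so we can join this point to an unused vertex at distance greater than $L$. If $L\le m$, we choose any unused vertex. In both cases, an embedded loop containing a connecting edge has length at least $L$, as one sees by considering the last such edge to be added.

An embedded loop of $\Gamma$ has length at least $cm'\log n'\ge cm\kappa$. A homologically nontrivial loop of $B$ has length at least $c\eta\log(h+1)\sqrt{D/m}$. Since a shortest homologically nontrivial loop of $K$ is embedded, the result follows from \eqref{eq:F}.
\end{proof}

\noindent{\it The surface.}
Remove from $B$ the disk of circumference $1$ around each point of $P$, and call the result $B^\circ$. Replace each vertex of $\Gamma$ with a fixed Riemannian sphere with six or seven holes, whose boundary circles have length $1$. Replace each edge $e$ of $K$, of length $l_e$, with the flat cylinder $S^1\times[0,l_e]$. We obtain a closed Riemann surface $X_0$ of genus
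$$
g_0=h+1+2n'+n.
$$
Our choice of $\eta$ and $D_0$ ensures that $g_0\le g$.

There is a natural map $\pi:X_0\to K$ which collapses the spheres to vertices and the cylinders to edges. On $B^\circ$, we take it to be a $C$-Lipschitz map to $B$ which shrinks each boundary circle to its center. It is onto in integral first homology, with kernel of rank $g_0-h-1$.

\begin{lemma}\label{lem:energy}
If the Poincar\'e dual of $\Omega\in H^1(X_0;\Z)$ has nonzero image in $H_1(K;\Z)$, then $|\Omega|^2\ge cF$.
\end{lemma}

\begin{proof}
Let $u:X_0\to S^1$ be the harmonic map with $[du]=\Omega$. Set $E=|\Omega|^2=\int|du|^2$ and $w=e^{2\pi iu}$.

Let $w_v$ be the mean of $w$ on the sphere at the vertex $v$, and $w_p$ its mean on the boundary circle of $B^\circ$ around $p\in P$. The means of $w$ on the two ends of a cylinder differ by at most $\sqrt{l_e}$ times the $L^2$-norm of $dw$ on the cylinder. Combining this with the Poincar\'e and trace inequalities on the spheres, and with \eqref{eq:gap}, we find $a\in\mathbb C$ such that
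$$
\sum_v|w_v-a|^2\le Cm'E\qquad\text{and then}\qquad\sum_p|w_p-a|^2\le CmE.
$$
Extend $w|_{B^\circ}$ over the removed disks by reflection, which multiplies its energy by at most $C$. The balls $B(p,4)$ cover $B$ with bounded overlap and satisfy uniform Poincar\'e and trace inequalities. Hence
$$
\int_{B^\circ}|w-a|^2\le CE+C\sum_p|w_p-a|^2\le CmE.
$$

We have $|e^{2\pi it}-a|\ge1$ for all $t$ in some interval $J$ of length $1/2$. By the coarea formula,
$$
\int_J\length(B^\circ\cap\{u=t\})\,dt\le\int_{B^\circ}|w-a|\,|du|\le C\sqrt m\,E.
$$
So some generic level set $z$ of $u$ has length at most $C\sqrt m\,E$ in $B^\circ$. The image of this part of $z$ has length at most $CE$ in $K$.

The oriented cycle $z$ is dual to $\Omega$. Up to sign, the coefficient of the edge $e$ in $\pi_*z$ is the degree $d_e$ of $u$ on the core of the corresponding cylinder. The energy of $u$ on that cylinder is at least $l_ed_e^2\ge l_e|d_e|$. After cancellation along the edges, $\pi_*z$ is thus a sum of loops of total length at most $CE$. One of them is homologically nontrivial, and Lemma \ref{lem:K} gives $CE\ge cF$.
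\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{theo:D}]
By Lemma \ref{lem:energy}, the lattice vectors of $X_0$ with squared norm less than $cF$ span a space of dimension at most $g_0-h-1$. Take the product of the Jacobian of $X_0$ with $g-g_0$ copies of a rectangular torus of unit area whose long side has squared length at least $F$. In the product, the lattice vectors of squared norm less than $cF$ span a space of dimension at most $g-h-1<k$.

This product is a limit of Jacobians of genus $g$, obtained by pinching the separating curves of a connected sum, \cf~\cite[Chapter III]{fay}. Successive minima are continuous, so some surface $X$ of genus $g$ has $\Lambda_k(X)\ge cF/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:E}]
For $k=g$, we have $F=(g\log^22)^{1/3}$. In general, \eqref{eq:F} gives
$$
\frac F{\log(g+1)}\ge c\,\frac{D^{1/3}}{\log(D+1)},
$$
and $D\to\infty$ when $k/g\to1$.
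\end{proof}

\end{document}
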